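\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\ba}{\mathbf a}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\rR}{\mathrm R}
\newcommand{\pa}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\const}{\mathrm{const}}
\DeclareMathOperator{\Var}{Var}
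\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Specific heat of planar Ising ferromagnets]
{A universal logarithmic bound for the specific heat\\ of planar Ising ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The specific heat of the square lattice Ising model diverges logarithmically. Disorder of any strength is expected never to make this singularity stronger, that is, the exponent $\alpha$ should remain nonpositive. We prove this for all ferromagnetic Ising models on all planar graphs, without any periodicity, independence or criticality assumption. The variance of the energy carried by $m$ edges with bounded couplings is $O(m\log m)$, and the mean energy per site is a log-Lipschitz function of the temperature. Both bounds are sharp. The proof uses primitives of products of discrete fermions and a topological Schwarz lemma.
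\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The specific heat in the planar Ising model}

\subsubsection{Historical background}
Onsager \cite{Ons} found that the specific heat of the Ising model on $\Z^2$ grows like $\log|\beta-\beta_c|^{-1}$ near the critical point. In the usual notation $|\beta-\beta_c|^{-\alpha}$, this is the borderline value $\alpha=0$. The free energy has since been computed for doubly periodic graphs (see \cite{CDC}) and for $Z$-invariant weights on isoradial graphs \cite{BdTR}, where the same logarithm appears.

Much less is known when there is no exact solution. The argument of Harris \cite{Har} suggests that a model with independent random couplings cannot have $\alpha>0$, and singles out the planar Ising model as the marginal case. Dotsenko and Dotsenko \cite{DD} predicted that weak disorder turns the logarithm into a double logarithm. For layered couplings, McCoy and Wu \cite{MW} in the random case and Luck \cite{Luck} in the aperiodic case found that the singularity either persists or becomes weaker. All these predictions agree that Onsager's singularity is never exceeded.

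The general rigorous results stop short of this statement. The theorems of Aizenman and Wehr \cite{AW} for independent disorder, and of Raoufi \cite{Rao} for amenable transitive graphs, show that the energy is continuous, which does not bound $\alpha$ by $0$. Chayes, Chayes, Fisher and Spencer \cite{CCFS} proved the inequality $\nu\ge 2/d$ for a finite-size correlation length under independent disorder. It yields $\alpha\le0$ only in combination with hyperscaling, which was established for the homogeneous model on $\Z^2$ in \cite{DCM}. Recently, crossing estimates were obtained for disorder that vanishes with the mesh \cite{Mah}, and convergence of interfaces to SLE was announced for fixed, sufficiently weak independent disorder \cite{OA1,OA2}. To the best of our knowledge, the inequality $\alpha\le0$ has remained open for general disorder, already on $\Z^2$.

\subsubsection{Our results}
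We show that $\alpha\le 0$, in the sharp logarithmic form, is a consequence of planarity and ferromagnetism alone. The estimates are deterministic and hold in finite volume with absolute constants. They apply to random and diluted bonds, to aperiodic tilings and to each realization of a random planar map. We do not address the finer double logarithm of \cite{DD}.

The key tool comes from the work of Smirnov \cite{Smi} and of Chelkak and Smirnov \cite{CS} on conformal invariance: \emph{the square of a discrete fermion has a well-defined primitive, and this primitive obeys a maximum principle.} In \cite{CS} the weights are critical and isoradial, and the primitive is used to solve a boundary value problem. Chelkak \cite{Che} extended it to arbitrary weights and interpreted the result as a space-like surface in Minkowski space, called an s-embedding. The local formulae of Section~\ref{SectQuad} are a matrix form of his construction.

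We integrate the products of fermions having sources at \emph{two different} edges $a$ and $b$. This gives a space-like cylinder in the space of $2\times2$ matrices. It is an instance of the t-embeddings with origami maps of \cite{KLRR,CLR}, and its projections are T-graphs in the sense of \cite{KS}. The regularity theory of \cite{Che,CLR} needs a non-degeneracy assumption on the surface, which is not available for general weights. We replace it by a Schwarz lemma that uses only the degree of a map, in the spirit of topological function theory \cite{Why}.

\subsubsection{Other lattice models}
The result is specific to the Ising model. For instance, the planar Potts model with more than four states has a discontinuous transition \cite{DGHMT}. The closest analogue known to us concerns uniform spanning trees. Schild, Rao and Srivastava \cite{SRS} bounded by $O(\log^2 n)$ the norm of the entrywise absolute value of the transfer current matrix of any graph. Their method is unrelated to ours.

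\subsection{Setup and main results}
Let $G=(V,E)$ be a finite planar graph with couplings $J_e>0$. For $\sigma\in\{\pm1\}^V$ and an edge $e=uu'$, put $\sigma_e:=\sigma_u\sigma_{u'}$. The Ising measure is proportional to $\exp\sum_e J_e\sigma_e$. Wired boundary conditions are covered by merging the boundary vertices of a face. We write
\[
K(a,b):=\Cov(\sigma_a,\sigma_b)\in[0,1],\qquad a,b\in E,
\]
for the energy--energy correlation. Throughout the paper, $\const$ stands for a positive \emph{absolute} constant, which may change from line to line.

\begin{maintheorem}[variance of the energy]\label{ThmA}
For every set $E_0\subset E$ of $m\ge1$ edges and all real numbers $x_e$,
\[
\Var\Big(\sum_{e\in E_0}x_e\sigma_e\Big)\le\const\cdot\log(2m)\sum_{e\in E_0}\frac{x_e^2}{\tanh^2 (2J_e)}\,.
\]
In particular, $\Var\big(\sum_{e\in E_0}J_e\sigma_e\big)\le\const\cdot\log(2m)\sum_{e\in E_0}(1+J_e^2)$.
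\end{maintheorem}

Now let $G$ be a simple graph with $n$ vertices. Denote by $Z(\beta)$ the partition function for the couplings $\beta J_e$, and by $\mathcal E(\beta):=n^{-1}(\log Z)'(\beta)$ the mean energy per site, taken with the opposite sign.

\begin{maintheorem}[modulus of continuity of the energy]\label{ThmB}
For all $\beta>0$ and $0<\delta\le\frac12\min(\beta,1)$,
\[
0\le \mathcal E(\beta+\delta)-\mathcal E(\beta)\le\const\cdot\Big(1+\frac1{\beta^2}+\frac1n\sum_{e\in E}J_e^2\Big)\cdot\delta\log\frac1\delta\,.
\]
\end{maintheorem}

The bound does not depend on the volume, so it passes to thermodynamic limits. For example, the quenched free energy of the model on $\Z^2$ with any stationary ergodic couplings $J_e\ge0$ of finite variance has a locally log-Lipschitz derivative. Hence $\alpha\le0$, see Corollary~\ref{CorAlpha}. Onsager's formula shows that neither logarithm can be improved.

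Both theorems are deduced from a pointwise inequality.

\begin{maintheorem}[convolution inequality]\label{ThmC}
For all $a,b\in E$,
\[
\sum_{e\in E}\tanh^2(2J_e)\,K(a,e)K(e,b)\le\const\cdot K(a,b)\log\frac{2}{K(a,b)}\,,
\]
where the right-hand side is $0$ if $K(a,b)=0$.
\end{maintheorem}

The form of this inequality is what one expects on the critical square lattice. There $K(a,b)$ decays like $|a-b|^{-2}$, and the convolution of two such kernels has an extra logarithm.

\subsection{Organization of the paper}
In Section~\ref{SectModel} we recall the Kadanoff--Ceva fermions and write $K(a,e)$ as a Wronskian. In Section~\ref{SectInt} we integrate their products and construct a cylinder of circumference $1$. Every edge $e$ occupies a disc on it, whose squared radius is proportional to the corresponding term in Theorem~\ref{ThmC} divided by $K(a,b)$. The discs are disjoint, so it remains to bound the length of the cylinder.

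Section~\ref{SectSchwarz} contains the main estimate: the primitive of a squared fermion with a source at $a$ contracts as one moves along the cylinder towards $b$. Its total contraction is at most a power of $K(a,b)$, so the length is logarithmic. This is made precise in Section~\ref{SectConv}. Some care is needed there, because lengths are Lorentzian and the cylinder may be almost light-like. Theorems~\ref{ThmA} and~\ref{ThmB} are proved in Section~\ref{SectHeat}. The Appendix contains two elementary lemmas on $2\times2$ matrices.

\section{Ising model on planar graphs. Two-point fermions}\label{SectModel}

\subsection{Preliminaries. Reduction to separated edges}

\begin{lemma}\label{LemPos}
One has $K(a,b)\ge0$. If $G$ is loopless and $2$-connected, then $K(a,b)>0$.
\end{lemma}

\begin{proof}
We use Ginibre's argument \cite{Gin}. Let $\sigma,\sigma'$ be independent samples and $t_u:=\sigma_u\sigma'_u$. Then $K(a,b)=\frac12\E[(1-t_a)(1-t_b)\sigma_a\sigma_b]$. Given $t$, the configuration $\sigma$ is an Ising model with couplings $J_e(1+t_e)\ge0$, so every $t$ contributes a nonnegative amount.

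In a $2$-connected graph, two edges $a\ne b$ lie on a common cycle. Removing them leaves two arcs. Take $t=1$ on the vertices of one arc and $t=-1$ elsewhere. Then $t_a=t_b=-1$, and the couplings along both arcs are positive. So the conditional mean of $\sigma_a\sigma_b$ is positive by Griffiths' inequalities. The case $a=b$ is clear.
\end{proof}

\begin{lemma}\label{LemRed}
It is enough to prove Theorem~\ref{ThmC} when $G$ is a loopless $2$-connected graph embedded in the sphere, the edges $a,b$ have no common endpoint, and they are adjacent to two distinct faces $f_a$ and $f_b$, respectively.
\end{lemma}

\begin{proof}
Loops can be deleted. Add edges with coupling $\varepsilon$, and new vertices if necessary, to make $G$ $2$-connected. Next to $a$, draw a new path of three edges joining its endpoints, with couplings $1/\varepsilon,\varepsilon,1/\varepsilon$. Let $a'$ be its middle edge, and let $f_a$ be the new face between $a$ and the path. Do the same for $b$, on the other side of the edge if $b=a$.

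Apply the theorem to $a',b'$ and drop the terms corresponding to new edges, which are nonnegative. As $\varepsilon\to0$, the correlations of $\sigma_{a'},\sigma_{b'}$ with each other and with the old edges converge to those of $\sigma_a,\sigma_b$ in the original model.
\end{proof}

We work under these assumptions until the end of Section~\ref{SectConv}, and put
\[
\kappa:=K(a,b)\in(0,1].
\]

\subsection{Spinors and the propagation equation}
Join each face $f$ of $G$ to each of its vertices $u$ by a segment, oriented from $f$ to $u$. Such a segment $c$ is called a \emph{corner}, and its endpoints are denoted by $f(c)$ and $u(c)$. The corners cut the sphere into \emph{quads}, one for each edge $e$. We use the same letter for an edge and its quad. Define $\theta_e\in(0,\frac\pi2)$ by
\begin{equation}\label{Theta}
\sin\theta_e=\tanh(2J_e),\qquad\text{so that}\qquad d\theta_e/dJ_e=2\cos\theta_e .
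\end{equation}

The corners are the vertices of the medial graph of $G$. A \emph{spinor} is a real function on the double cover of this graph branching over all its faces, which takes opposite values on the two sheets. The product of two spinors is an ordinary function of a corner.

List the sides of a quad $e$ counterclockwise as $c_0,c_1,c_2,c_3$, so that $u(c_0)=u(c_1)$, and fix consecutive lifts of these corners to the double cover. The quad lies on the left of $c_0,c_2$ and on the right of $c_1,c_3$. With $\theta=\theta_e$, put
\[
n_0=(1,0),\quad n_1=(\cos\theta,\sin\theta),\quad n_2=(0,1),\quad n_3=(-\sin\theta,\cos\theta).
\]

\begin{definition}
A spinor $X$ satisfies the \emph{propagation equation} in the quad $e$ if there is a vector $X[e]\in\R^2$ such that $X(c_j)=\langle X[e],n_j\rangle$ for $j=0,1,2,3$.
\end{definition}

This is the real form of s-holomorphicity, cf.\ \cite[Section 3.2]{CS}. The next proposition is the only fact about fermions that we quote. It goes back to \cite{KC}; see also \cite{Mer}, \cite[Section 3]{CCK} and \cite[Section 2.1]{Che}.

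\begin{proposition}[two-point fermion]\label{PropKC}
For each corner $d$, with a fixed lift, there is a spinor $X_d$ with the following properties.
\begin{enumerate}
\item[(i)] It satisfies the propagation equation in every quad, provided that its value at $d$ is taken to be $+1$ in the quad on the left of $d$ and $-1$ in the quad on the right.
\item[(ii)] For $c\ne d$,
\[
X_d(c)=\pm\,\E\Big[\sigma_{u(c)}\sigma_{u(d)}\exp\Big(-2\sum_{e\in\gamma}J_e\sigma_e\Big)\Big],
\]
where $\gamma$ is the set of edges crossed by a simple dual path from $f(c)$ to $f(d)$. The sign does not depend on the couplings.
\end{enumerate}
\end{proposition}

Changing the signs of some couplings cannot increase the partition function of a ferromagnet. Hence $|X_d|\le1$.

\subsection{Energy correlations as Wronskians}
Let $a_1,a_2$ be the two sides of the quad $a$ that start at $f_a$, and define $b_1,b_2$ similarly. Put
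\[
A_j:=X_{a_j},\qquad B_j:=X_{b_j},\qquad \cA:=\operatorname{span}(A_1,A_2),\qquad\cB:=\operatorname{span}(B_1,B_2).
\]
We write $x\wedge y:=x_1y_2-x_2y_1$ for $x,y\in\R^2$.

\begin{proposition}\label{PropWr}
One has $g:=A_2(a_1)=-A_1(a_2)=\pm\E\sigma_a$, and for every edge $e$,
\begin{equation}\label{Wr}
A_1[e]\wedge A_2[e]=\pm\frac{K(a,e)}{\cos\theta_e}\,,
\end{equation}
with a sign that does not depend on $e$. The same holds for $b$ and $B_1,B_2$.
\end{proposition}

\begin{proof}
Let $A_2'$ be the spinor $A_2$ for the model in which $\theta_e$ is replaced by $\theta_e+\varepsilon$. Sum the expression $\sum_j(-1)^jA_1(c_j)A_2'(c_j)$ over all quads. Each corner appears twice with opposite signs, so only the two sources contribute, and the total is $2A_2'(a_1)+2A_1(a_2)$.

On the other hand, $(n_0,n_2)$ and $(n_1,n_3)$ are orthonormal bases, so every quad other than $e$ contributes $0$. Let $x=A_1[e]$ and $x'=A_2'[e]$, and let $x_\varepsilon$ be $x$ rotated by the angle $\varepsilon$. The quad $e$ contributes
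\[
\langle x,x'\rangle-\langle x_\varepsilon,x'\rangle=-\varepsilon\, x\wedge x'+O(\varepsilon^2).
\]
For $\varepsilon=0$ we get $A_2(a_1)=-A_1(a_2)$. The terms of first order give $\pa g/\pa\theta_e=-\frac12A_1[e]\wedge A_2[e]$. Finally, $g=\pm\E\sigma_a$ by Proposition~\ref{PropKC}(ii), and $\pa\E\sigma_a/\pa J_e=K(a,e)$. It remains to use \eqref{Theta}.
\end{proof}

By Lemma~\ref{LemPos}, the map $X\mapsto X[e]$ is therefore a bijection from $\cA$ onto $\R^2$, and also from $\cB$ onto $\R^2$, for every $e$. Put
\[
\ba(c):=(A_1(c),A_2(c)),\qquad v_1:=\ba(b_1),\qquad v_2:=\ba(b_2).
\]
The corners $b_1,b_2$ share a face, so the corresponding vectors $n_j$ span a parallelogram of area $\cos\theta_b$. Thus \eqref{Wr} gives
\begin{equation}\label{V}
|v_1\wedge v_2|=\kappa,\qquad |v_1|,|v_2|\le\sqrt2 .
\end{equation}

\section{Integration of products of spinors}\label{SectInt}

\subsection{The primitive inside a quad}\label{SectQuad}
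Let $P_0,\dots,P_3$ be the vertices of a quad, where the side $c_j$ joins $P_j$ to $P_{j+1}$ and indices are taken modulo $4$. Choose an interior point $z$, the \emph{center}, and split the quad into four triangles $zP_jP_{j+1}$, each with an affine structure. Write $x\odot y:=\frac12(xy^\top+yx^\top)$. Let $\Pi$ be the map from the quad to symmetric $2\times2$ matrices that is affine on each triangle, vanishes at $z$, and takes at $P_j$ the value $\Pi_j$, where
\[
\Pi_0=\sin\theta\; n_3\odot n_0,\quad \Pi_1=\cos\theta\; n_0\odot n_1,\quad
\Pi_2=-\sin\theta\; n_1\odot n_2,\quad \Pi_3=\cos\theta\; n_2\odot n_3 .
\]
Put $\rho:=\frac12\sin\theta\cos\theta$. A direct computation gives, for $y\in\R^2$,
\begin{equation}\label{Pi}
\Pi_{j+1}-\Pi_j=(-1)^jn_jn_j^\top,\qquad \det\Pi_j=-\rho^2,\qquad
\Pi_jy\wedge\Pi_{j+1}y=-\rho\,\langle n_j,y\rangle^2 .
\end{equation}
We denote by $(Q\,|\,Q')$ the symmetric bilinear form on symmetric matrices such that $(Q\,|\,Q)=\det Q$. It has signature $(1,2)$.

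\begin{lemma}\label{LemQuad}
Let $x$ be an interior point and $P$ a boundary point of the quad, and let $y\ne0$.
\begin{enumerate}
\item[(i)] $\det\Pi(P)=-\rho^2$ and $\det(\Pi(x)-\Pi(P))<0$.
\item[(ii)] The Jacobian of $\Pi(\cdot)y$ is nonpositive. It vanishes on the $j$th triangle only if $\langle n_j,y\rangle=0$.
\item[(iii)] The image of the boundary of the quad under $\Pi(\cdot)y$ avoids the point $\Pi(x)y$ and has nonzero winding number around it.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The differences $\Pi_{j+1}-\Pi_j$ have rank one, and the differences $\Pi_{j+2}-\Pi_j$ are traceless. So $(\Pi_j\,|\,\Pi_k)\ge-\rho^2$, with equality for equal or adjacent indices. Therefore $\det\Pi(P)=-\rho^2$, and $(\Pi(P)\,|\,\Pi(P'))\ge-\rho^2$ for any two boundary points. Since $\Pi(x)=t\,\Pi(P')$ with $0\le t<1$, we get $\det(\Pi(x)-\Pi(P))\le-\rho^2(1-t)^2$.

(ii) This is the last identity in \eqref{Pi}.

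(iii) By (i), the image of the open quad is a connected set that avoids the image of the boundary. So the winding number is constant on it. By (ii), it is nonzero at a typical point of the image of a nondegenerate triangle, and such a triangle exists.
\end{proof}

\subsection{Primitives on the annulus and their degree}
Cut the sphere along the two disjoint slits $a_1\cup a_2$ and $b_1\cup b_2$. We obtain a closed annulus $S$. Each of its boundary components $\pa_a,\pa_b$ consists of four sides, the left and the right copies of two corners. Every spinor in $\cA+\cB$ has a definite value on each side of $S$ and satisfies the propagation equation in all quads.

Let $\wt S$ be the universal cover of $S$. Let $T$ be the deck transformation corresponding to one turn along $\pa_b$ with $S$ on the left. For $X,Y\in\cA+\cB$, there is a continuous function $H_{XY}$ on $\wt S$ which on each quad $e$ differs from $\langle\Pi(x)X[e],Y[e]\rangle$ by a constant. Indeed, by \eqref{Pi} the latter expression increases by $X(c)Y(c)$ along each oriented side $c$, so the definitions in adjacent quads agree. For $X=Y$, this is the primitive of the squared fermion from \cite{Smi,CS,Che}. We normalize all $H_{XY}$ to vanish at a fixed point, and set
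\[
\Phi_Y:=(H_{A_1Y},H_{A_2Y}):\wt S\to\R^2 .
\]
The increment of $\Phi_Y$ along a side $c$ is $Y(c)\ba(c)$. On the quad $e$, up to an additive constant,
\begin{equation}\label{Loc}
\Phi_Y(x)=\bA(e)\,\Pi(x)\,Y[e],
\end{equation}
where $\bA(e)$ is the matrix with rows $A_1[e],A_2[e]$.

Call $Y$ \emph{generic} if it does not vanish on any side of $S$. Any $Y$ can be made generic by an arbitrarily small perturbation from $\cA$, or from $\cB$. Formula \eqref{Wr} and Lemma~\ref{LemQuad}(ii) give our substitute for the maximum principle:
\begin{quote}
\emph{for generic $Y$, the Jacobian of $\Phi_Y$ is nonzero and has the same sign on all triangles. So almost every point has as many preimages as the absolute value of the degree.}
\end{quote}

Let $Y=F+\beta_1B_1+\beta_2B_2$ with $F\in\cA$. The increments of $\Phi_Y$ along the four consecutive sides of $\pa_b$ are
\begin{equation}\label{Bb}
Y(b_1^{L})v_1,\qquad (2\beta_1-Y(b_1^{L}))v_1,\qquad Y(b_2^{L})v_2,\qquad (2\beta_2-Y(b_2^{L}))v_2,
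\end{equation}
where $b_j^L$ is the left copy of $b_j$. Thus $\Phi_Y\circ T=\Phi_Y+p$ with $p=2\beta_1v_1+2\beta_2v_2$. By \eqref{V}, for each $p\in\R^2$ there is a unique $B_p\in\cB$ with this period. If $p\neq 0$, then $\Phi_{F+B_p}$ descends to a map from $S$ to the cylinder $\R^2/\Z p$. The function $\zeta\mapsto p\wedge\zeta$ is a coordinate along this cylinder.

For $Y=B_p$, the increments along the four sides of $\pa_a$ are
\begin{equation}\label{Ba}
B_p(a_1)\,(1,g),\qquad B_p(a_1)\,(1,-g),\qquad B_p(a_2)\,(-g,1),\qquad B_p(a_2)\,(g,1),
\end{equation}
with $|g|<1$. Their sum is $2(B_p(a_1),B_p(a_2))=-p$.

In the next lemma, $\Omega\subset S$ is a relatively open polygonal set that contains $\pa_b$ and is disjoint from $\pa_a$, and $\Gamma$ is its frontier in $S$. The choice $\Omega=S\setminus\pa_a$, $\Gamma=\pa_a$ is allowed.

\begin{lemma}[counting preimages]\label{LemDeg}
Let $F\in\cA$ and $p\ne0$.
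\begin{enumerate}
\item[(i)] If $F$ is generic, then $\Phi_F$ is single-valued on $S$, and $\Phi_F(\Omega)\subset\conv\Phi_F(\Gamma)$.
\item[(ii)] Let $Y=F+B_p$ be generic. Almost every $\zeta\in\R^2/\Z p$ such that $p\wedge\zeta$ is smaller, or larger, than all values of $p\wedge\Phi_Y$ on $\Gamma$ has at most one preimage in $\Omega$.
\item[(iii)] If $B_p$ is generic, then almost every point of $\R^2/\Z p$ has at most one preimage in $S$ under $\Phi_{B_p}$. Moreover, $p\wedge\Phi_{B_p}$ attains its maximum and minimum over $S$ on $\pa_a\cup\pa_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{Bb}, the image of $\pa_b$ is zero as a $1$-chain. So the degree of $\Phi_F|_\Omega$ vanishes outside $\conv\Phi_F(\Gamma)$. If a point of $\Omega$ were mapped outside this set, so would be an open piece of some triangle, and its image has positive area.

(ii) After cancelling overlapping segments in \eqref{Bb}, the image of $\pa_b$ becomes a periodic staircase with steps $2\beta_1v_1$ and $2\beta_2v_2$. This is a simple closed curve going around the cylinder. The degree at $\zeta$ is the intersection number of the image of $\pa\Omega$ with a ray from $\zeta$ to an end of the cylinder. The ray can be chosen to miss $\Phi_Y(\Gamma)$, so the degree is $0$ or $\pm1$.

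(iii) All four vectors \eqref{Ba} have positive scalar products with $(\sign B_p(a_1),\sign B_p(a_2))$. So the image of $\pa_a$ is also a simple closed curve going around the cylinder. Up to a sign, the degree is the difference of the indicator functions of the regions above the two curves. It is therefore $0$ or $\pm1$, and it vanishes beyond both curves. The last claim follows as in (i).
\end{proof}

The following observation lets us apply these counts to non-generic spinors.

\begin{lemma}\label{LemTwo}
Let $Q\subset\wt S$ be a closed quad lying over $e$, or its homothetic copy with respect to the center. Suppose that $Y[e]\ne0$, that $x$ is an interior point of $Q$, that $x'\notin Q$, and that $\Phi_Y(x)=\Phi_Y(x')$. Let $N$ and $N'$ be neighborhoods of $\Phi_Y(x)$ and $x'$. Then, for every generic $Y'$ close enough to $Y$, there is a nonempty open subset of $N$ whose points have a preimage under $\Phi_{Y'}$ in $Q$ and another one in $N'\setminus Q$.
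\end{lemma}

\begin{proof}
By \eqref{Loc} and Lemma~\ref{LemQuad}(iii), the curve $\Phi_Y(\pa Q)$ has nonzero winding number around $\Phi_Y(x)$. So $\Phi_{Y'}(Q)$ contains a fixed neighborhood of this point for all $Y'$ close to $Y$. An open piece of a triangle near $x'$ is mapped by $\Phi_{Y'}$ onto an open subset of this neighborhood.
\end{proof}

\subsection{The space-like cylinder}
Define a matrix-valued function $h$ on $\wt S$ by
\[
h(x)p:=\Phi_{B_p}(x),\qquad\text{so that}\qquad h(Tx)=h(x)+I .
\]
On the quad $e$, it equals $\bA(e)\Pi(x)\bB(e)$ up to a constant, where $\bB(e)p:=B_p[e]$. By \eqref{Wr} and \eqref{V},
\[
|\det\bA(e)|=\frac{K(a,e)}{\cos\theta_e}\,,\qquad |\det\bB(e)|=\frac{K(b,e)}{4\kappa\cos\theta_e}\,.
\]
We define $r_e>0$ by
\begin{equation}\label{Re}
r_e^2:=\rho^2\,|\det\bA(e)\det\bB(e)|=\frac{\tanh^2(2J_e)\,K(a,e)K(e,b)}{16\kappa}\,.
\end{equation}
Thus Theorem~\ref{ThmC} says that $\sum_er_e^2\le\const\cdot\log(2/\kappa)$.

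\begin{proposition}[space-like separation]\label{PropSpace}
Let $z$ be the center of a quad $Q\subset\wt S$ lying over $e$. Then $\det(h(x)-h(z))\ge0$ for all $x\in\wt S$, and
\[
\det(h(x)-h(z))\ge r_e^2\qquad\text{if $x$ is not an interior point of $Q$.}
\]
\end{proposition}

\begin{proof}
Let $Q^\circ$ be the open quad. We first show that
\begin{equation}\label{Strict}
\det(h(x)-h(y))>0\qquad\text{for all } y\in Q^\circ,\ x\notin Q^\circ .
\end{equation}
For $x\in\pa Q$, the determinant is nonzero by Lemma~\ref{LemQuad}(i). Suppose that it vanishes for some $x\notin Q$. Then $\Phi_{B_p}(x)=\Phi_{B_p}(y)$ for some $p\ne0$, and $B_p[e]\ne0$. Lemma~\ref{LemTwo}, applied with a generic $B_{p'}$ close to $B_p$, contradicts Lemma~\ref{LemDeg}(iii). So the determinant does not vanish on the connected set $\wt S\setminus Q^\circ$. It equals $1$ at $x=Ty$, which proves \eqref{Strict}.

It follows that $\det(h(P)-h(z))=r_e^2$ for $P\in\pa Q$. By homogeneity, $\det(h(x)-h(z))\ge0$ inside $Q$.

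Now let $x\notin Q^\circ$, and suppose that $W:=h(x)-h(z)$ has $\det W<r_e^2$. The matrices $M(P):=W^{-1}(h(P)-h(z))$, $P\in\pa Q$, have determinant larger than $1$. By Lemma~\ref{LemQuad}(iii), the first column of $M(P)$ winds around the origin. So for some $P$ this column is a positive multiple of $(1,0)$. Then $M(P)$ is triangular with positive eigenvalues, and one of them, say $\mu$, exceeds $1$. Choose $y\in Q^\circ$ on the segment $zP$ with $h(y)-h(z)=\mu^{-1}(h(P)-h(z))$. The matrix $W^{-1}(h(y)-h(x))=\mu^{-1}M(P)-I$ is singular, which contradicts \eqref{Strict}.
\end{proof}

Let $\rR$ be the rotation by $\pi/2$. We decompose
\[
h=\varphi I+\rR q,\qquad \varphi\in\R,\quad q=q^\top,
\]
and write $q[p]:=\langle qp,p\rangle$. Then $\varphi(Tx)=\varphi(x)+1$, while $q$ is single-valued on $S$. Moreover, $p\wedge hp=q[p]$. For the increments between any two points,
\begin{equation}\label{Det}
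\det\Delta h=(\Delta\varphi)^2+\det\Delta q\le(\Delta\varphi)^2+(\tfrac12\tr\Delta q)^2 .
\end{equation}
Choosing lifts with $|\Delta\varphi|\le\frac12$ in Proposition~\ref{PropSpace}, we obtain
\begin{equation}\label{Quarter}
\det(q(x)-q(z))\ge-\tfrac14\qquad\text{for every center $z$ and every $x\in S$.}
\end{equation}
We think of $\varphi$ as the angle on the cylinder and of $q$ as a time variable. We write $q>q'$ if $q-q'$ is positive definite.

\begin{remark}[change of basis]\label{RemBasis}
A change of basis $C\in\mathrm{SL}_2(\R)$ in the target plane replaces $\Phi_Y$, $p$, $h$ and $q$ by $C^{-1}\Phi_Y$, $C^{-1}p$, $C^{-1}hC$ and $C^\top qC$. It preserves $\varphi$, determinants, areas, the order $>$ and the statements of Lemmas~\ref{LemDeg} and~\ref{LemTwo}. A change of basis with determinant $-1$ has the same properties, except that it reverses the order.
\end{remark}

\section{Schwarz lemma for the primitives}\label{SectSchwarz}

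\subsection{A priori estimates}
In this subsection we use the original basis.

\begin{lemma}\label{LemU}
Let $F=\xi_1A_1+\xi_2A_2$ be generic. Then $\diam\Phi_F(S)\le4|\xi|$. Moreover, $F$ can be chosen so that
\begin{equation}\label{Areas}
\Area\conv\Phi_F(S)\le16,\qquad \Area\conv\Phi_F(\pa_b)\ge\tfrac18\kappa^2 .
\end{equation}
\end{lemma}

\begin{proof}
The closed curve $\Phi_F(\pa_a)$ has four sides of length at most $2|\xi|$. So the first claim follows from Lemma~\ref{LemDeg}(i). Now take a unit vector $\xi$ such that $F$ is generic and $|\langle\xi,v_j\rangle|\ge\frac12|v_j|$ for $j=1,2$. The convex hull of $\Phi_F(\pa_b)$ is a triangle spanned by $F(b_1)v_1$ and $F(b_2)v_2$, where $F(b_j)=\langle\xi,v_j\rangle$. Its area is at least $\frac18|v_1||v_2|\kappa\ge\frac18\kappa^2$.
\end{proof}

\begin{lemma}\label{LemApriori}
For all $x,x'\in S$, one has $\det(q(x)-q(x'))\le\const\cdot\kappa^{-4}$. If $x$ and $x'$ lie on the same boundary component, then $\det(q(x)-q(x'))\le8$.
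\end{lemma}

\begin{proof}
We start with the second claim. In the basis $v_1,v_2$, the vector $p$ has coordinates $(2\beta_1,2\beta_2)$, and $|B_p|\le|\beta_1|+|\beta_2|$. So in this basis, the increment of $h$ along a side of $\pa_b$ has entries at most $\frac12$ in absolute value. By \eqref{Ba}, the same is true for $\pa_a$ in the original basis. Two points of one component have lifts joined by at most four sides. Hence $\det\Delta q\le\det\Delta h\le8$.

For the first claim, it is enough to show that $q[p]$ varies by at most $\const\cdot\kappa^{-2}$ on $S$, for every unit vector $p$. By continuity, we may assume that $B_p$ is generic and $\beta_1\beta_2\ne0$. By \eqref{V}, $|\beta_j|\le\kappa^{-1}$. So $q[p]$ varies by at most $\const\cdot\kappa^{-1}$ on each boundary component. In view of Lemma~\ref{LemDeg}(iii), it remains to bound the difference between the two components.

Choose $F\in\cA$ so that $Y=F+B_p$ has $Y(b_1^L)=6\beta_1$ and $Y(b_2^L)=-4\beta_2$. By \eqref{V}, the coefficients of $F$ are at most $\const\cdot\kappa^{-2}$. Place the start of the broken line \eqref{Bb} at the origin. Its first side is the segment from $0$ to $6\beta_1v_1$. Its third side, translated by $p$, joins $4\beta_1v_1+2\beta_2v_2$ to $4\beta_1v_1-2\beta_2v_2$. These two segments cross transversally, and they still do so after we perturb $F$ to make $F$ and $Y$ generic. The images of the two adjacent triangles then overlap in an open set that accumulates at the crossing point.

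By Lemma~\ref{LemDeg}(ii) with $\Gamma=\pa_a$, this is impossible if the ranges of $p\wedge\Phi_Y=q[p]+p\wedge\Phi_F$ on $\pa_a$ and on $\pa_b$ are disjoint. So the ranges intersect. Since $\diam\Phi_F(S)\le\const\cdot\kappa^{-2}$ by Lemma~\ref{LemU}, the required bound follows.
\end{proof}

\subsection{Contraction along the cylinder}
From now on, we fix $F$ as in \eqref{Areas} and write $U:=\Phi_F$. For a center $y$, let
\[
D(y):=\{x\in S: q(x)\not>q(y)\},\qquad \cH(y):=\conv U(D(y)).
\]
These compact sets increase with $q(y)$.

\begin{definition}
For two centers $y,z$, we write $y\prec z$ if
\[
q(z)>q(y)\qquad\text{and}\qquad \lambda(y,z):=\sqrt{\det(q(z)-q(y))}\ge100 .
\]
We write $y\ll z$ if, in addition, every $x\in S$ satisfies $q(x)>q(y)$ or $q(x)<q(z)$.
\end{definition}

Minkowski's determinant inequality gives $\lambda(x,z)\ge\lambda(x,y)+\lambda(y,z)$ for $x\prec y\prec z$. In particular, $\prec$ is a strict partial order.

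\begin{proposition}[Schwarz lemma]\label{PropSchwarz}
Let $y_1\ll y_2\prec y_3$. Suppose that $q<q(y_2)$ on $\pa_b$ and $q>q(y_3)$ on $\pa_a$. Then
\[
\Area\cH(y_1)\le\frac{16}{\lambda(y_2,y_3)}\,\Area\cH(y_3).
\]
\end{proposition}

The idea is that a large multiple of $h$ dominates $U$ near $y_3$, and this forces $U+hp$ to be injective near $y_2$. So the difference quotients of $U$ with respect to $h$ cannot be large.

\begin{proof}
Put $\lambda:=\lambda(y_2,y_3)$ and choose a basis in which $q(y_3)-q(y_2)=\lambda I$. Subtracting a constant, assume that $U(y_2)=0$. Let $d:=\diam\cH(y_3)$, so that $|U|\le d$ on $D(y_3)$.

\smallskip
\noindent\emph{Step 1. If $\tr q(x)=\tr q(y_2)$, then $|U(x)|\le4d/\lambda$.}

We may assume that $U(x)\ne0$. The matrix $q(x)-q(y_2)$ is traceless, so its norm is at most $\frac12$ by \eqref{Quarter}. Fix a lift of $y_2$, and consider the two lifts of $x$ for which $\varphi(x)-\varphi(y_2)\in[1,3)$. The corresponding increments of $h$ are invertible matrices $W$ and $W+I$ of norm at most $4$. The vectors $-W^{-1}U(x)$ and $-(W+I)^{-1}U(x)$ are nonzero and distinct. So for one of them, which we call $p$, the spinor $Y:=F+B_p$ has $Y[e]\ne0$ in the quad $e$ of $y_2$. By the choice of $p$, the map $\Phi_Y=U+hp$ takes the same value at $y_2$ and at the corresponding lift of $x$. Also $|U(x)|\le4|p|$.

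Suppose that $|p|>d/\lambda$, and consider
\[
\Omega:=\{x'\in S:\ q(x')[p]<q(y_3)[p]\}.
\]
This set contains $\pa_b$, $y_2$ and $x$. Its closure lies in $D(y_3)$ and is disjoint from $\pa_a$. On its frontier,
\[
p\wedge\Phi_Y\ \ge\ q(y_3)[p]-|p|d\ =\ q(y_2)[p]+\lambda|p|^2-|p|d\ >\ p\wedge\Phi_Y(y_2).
\]
All of this remains true, with a uniform margin, if $p$ is replaced by a nearby vector $p'$ for which $F+B_{p'}$ is generic. By Lemma~\ref{LemDeg}(ii), almost every point near $\Phi_Y(y_2)$ then has at most one preimage in $\Omega$. This contradicts Lemma~\ref{LemTwo}, applied to a small homothetic copy of the quad around $y_2$ and to the point $x$. Hence $|p|\le d/\lambda$.

\smallskip
\noindent\emph{Step 2. One has $\diam\cH(y_1)\le8d/\lambda$.}

The set $\{\tr q<\tr q(y_2)\}$ contains $\pa_b$ and is disjoint from $\pa_a$. Since $y_1\ll y_2$, it also contains $D(y_1)$. Step~1 applies on its frontier. By Lemma~\ref{LemDeg}(i), $|U|\le4d/\lambda$ on $D(y_1)$.

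\smallskip
\noindent\emph{Step 3. Comparison of areas.}

Let $w$ be the width of $\cH(y_3)$ in the direction perpendicular to a diameter. By convexity, $\Area\cH(y_3)\ge\frac12wd$. Since $\cH(y_1)\subset\cH(y_3)$, Step~2 gives $\Area\cH(y_1)\le8wd/\lambda$.
\end{proof}

\section{Proof of the convolution inequality}\label{SectConv}

We bound separately the antichains and the chains of the finite partially ordered set of centers.

\subsection{Antichains}

\begin{proposition}\label{PropAnti}
If the centers of the quads $e\in E'$ are pairwise incomparable for $\prec$, then $\sum_{e\in E'}r_e^2\le\const$.
\end{proposition}

\begin{proof}
A symmetric matrix with positive determinant is definite. So any two of these centers satisfy $-\frac14\le\det\Delta q<100^2$, where the lower bound is \eqref{Quarter}. By Lemma~\ref{LemA1}, there is a basis in which $\frac12\tr q$ varies by at most $250$ on them.

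Map each center to the point $(\varphi,\frac12\tr q)$ of the Euclidean cylinder $(\R/\Z)\times\R$. By \eqref{Det} and Proposition~\ref{PropSpace}, any two distinct lifts of the centers of $e$ and $e'$ are mapped to points at distance at least $\max(r_e,r_{e'})$. This includes the case $e=e'$, which gives $r_e\le1$. Therefore the open discs of radii $\frac12r_e$ around these points are embedded and disjoint. They lie in a part of the cylinder of area $251$.
\end{proof}

\subsection{Chains}
The Schwarz lemma requires the relation $\ll$, which may fail along a long chain. The next lemma shows that in this case $\lambda$ grows exponentially, and this compensates for the loss.

\begin{lemma}\label{LemExp}
Let $z_0\prec z_1\prec\dots\prec z_n$ with $n\ge1$. If $z_0\not\ll z_n$, then $\lambda(z_0,z_n)\ge50^n$.
\end{lemma}

\begin{proof}
There is a point $x$ with $q(x)\not>q(z_0)$ and $q(x)\not<q(z_n)$. Then none of the matrices $Q_l:=q(z_l)-q(x)$ is definite. Together with \eqref{Quarter}, this gives $-\frac14\le\det Q_l\le0$. Now apply Lemma~\ref{LemA2}.
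\end{proof}

\begin{proposition}\label{PropChain}
Every chain $z_1\prec\dots\prec z_N$ has $N\le\const\cdot\log(2/\kappa)$.
\end{proposition}

\begin{proof}
Put $i_0:=1$. Let $i_{k+1}$ be the smallest index $j>i_k$ such that $z_{i_k}\ll z_j$, as long as there is one. Let $i_M$ be the last index obtained, and set
\[
y_k:=z_{i_k},\qquad n_k:=i_{k+1}-i_k,\qquad \lambda_k:=\lambda(y_k,y_{k+1}).
\]
By minimality and Lemma~\ref{LemExp},
\begin{equation}\label{Lk}
\lambda_k\ge\max(100,\,50^{n_k-1})\ge16\cdot2^{n_k}.
\end{equation}
By Lemma~\ref{LemApriori}, all values of $\lambda$ are at most $\const\cdot\kappa^{-2}$. Hence each $n_k$ is at most $\const\cdot\log(2/\kappa)$. By Lemma~\ref{LemExp}, so is $N-i_M$. We may thus assume that $M\ge8$, and it suffices to bound $n_4+\dots+n_{M-4}$.

We first locate the boundary components. Fix $p$ with $B_p$ generic. By Lemma~\ref{LemDeg}(iii), the minimum of $q[p]$ is attained at a boundary point $x$. Then $q(x)\not>q(y_0)$, so $q(x)<q(y_1)$. Let $x'$ lie on the same boundary component. If $q(x')>q(y_2)$, then $\det(q(x')-q(x))\ge\lambda_1^2>8$, contrary to Lemma~\ref{LemApriori}. Since $y_2\ll y_3$, we conclude that $q<q(y_3)$ on this whole component. Starting from the maximum of $q[p]$, we find in the same way a component on which $q>q(y_{M-3})$. The two components are distinct.

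Reversing the order $>$ reverses both $\prec$ and $\ll$, and preserves \eqref{Lk} after renumbering. So, by Remark~\ref{RemBasis}, we may assume that
\[
q<q(y_3)\ \text{ on }\pa_b,\qquad q>q(y_{M-3})\ \text{ on }\pa_a .
\]
Let $s_k:=\Area\cH(y_k)$. For $4\le k\le M-4$, Proposition~\ref{PropSchwarz} and \eqref{Lk} give $s_{k-1}\le2^{-n_k}s_{k+1}$. Since $\pa_b\subset D(y_3)$, the bounds \eqref{Areas} give $\frac18\kappa^2\le s_k\le16$ for $k\ge3$. Multiplying the inequalities, we obtain
\[
2^{\,n_4+\dots+n_{M-4}}\le\frac{s_{M-4}\,s_{M-3}}{s_3\,s_4}\le\Big(\frac{128}{\kappa^2}\Big)^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
Assign to each center the length of the longest chain ending at it. Centers with the same label form an antichain. By Propositions~\ref{PropAnti} and~\ref{PropChain}, $\sum_er_e^2\le\const\cdot\log(2/\kappa)$. In view of \eqref{Re} and Lemma~\ref{LemRed}, this is the required inequality.
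\end{proof}

\section{Bounds for the specific heat}\label{SectHeat}

We return to an arbitrary finite planar graph.

\subsection{Variance of the energy}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
Let $t_e:=\tanh(2J_e)$, and consider the symmetric matrix $M(a,b):=t_at_bK(a,b)$, $a,b\in E_0$. Its entries are nonnegative. Distinguishing the cases $K\ge\frac1{2m}$ and $K<\frac1{2m}$, we see that
\[
K\log(2/K)\le\big(K+\tfrac1m\big)\log(4m)\qquad\text{for }K\in[0,1].
\]
So Theorem~\ref{ThmC} gives the entrywise bound
\[
M^2(a,b)\le\const\cdot\log(2m)\,\big(M(a,b)+\tfrac1m\big).
\]
The largest eigenvalue $\Lambda$ of $M$ has a unit eigenvector with nonnegative entries. Testing the bound on it, we get $\Lambda^2\le\const\cdot\log(2m)(\Lambda+1)$. Hence $\Lambda\le\const\cdot\log(2m)$, which is the first claim. The second one follows from $J/\tanh(2J)\le\frac12+J$.
\end{proof}

\begin{remark}
The constants in Theorems~\ref{ThmA} and~\ref{ThmC} do not depend on $G$. So both theorems hold for every infinite-volume limit of Ising measures on finite planar graphs.
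\end{remark}

\subsection{Modulus of continuity of the energy}
We use the following consequence of the planar separator theorem \cite[Lemma 1]{Fre}. For $r\ge16$, the edges of a simple planar graph with $n$ vertices can be divided into regions with at most $r$ vertices each, so that
\[
k:=\sum_u\,(\text{number of regions containing }u\ -\ 1)\le\const\cdot n/\sqrt r .
\]
Here the sum is over non-isolated vertices, and one region suffices if $n\le r$.

\begin{proof}[Proof of Theorem~\ref{ThmB}]
Take $r:=\lceil\delta^{-4}\rceil$. Let $G'$ be the disjoint union of the regions, each with its own copies of the shared vertices, together with the isolated vertices of $G$. Write $\mathcal F$ and $\mathcal F_1$ for the logarithms of the partition functions of $G$ and $G'$.

The number $\exp(\mathcal F-\mathcal F_1)$ is the probability, in $G'$, that all copies of each vertex have the same spin. This event is an intersection of $k$ equalities between two spins. Conditioning on some of them gives a ferromagnet again, in which the next one has probability at least $\frac12$. Therefore, at every temperature,
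\begin{equation}\label{Split}
0\le\mathcal F_1-\mathcal F\le k\log2\le\const\cdot n\delta^2 .
\end{equation}
The regions are independent, and each has at most $3r$ edges. So Theorem~\ref{ThmA} gives, on $[\beta/2,\infty)$,
\[
\mathcal F_1''\le\const\cdot\log r\sum_{e\in E}(\beta^{-2}+J_e^2).
\]
Both $\mathcal F$ and $\mathcal F_1$ are convex. Using \eqref{Split} in the second line, we get
\begin{align*}
0\le\mathcal F'(\beta+\delta)-\mathcal F'(\beta)
&\le\delta^{-1}\big[\mathcal F(\beta+2\delta)-\mathcal F(\beta+\delta)-\mathcal F(\beta)+\mathcal F(\beta-\delta)\big]\\
&\le\mathcal F_1'(\beta+2\delta)-\mathcal F_1'(\beta-\delta)+\const\cdot n\delta\\
&\le\const\cdot\delta\log\frac1\delta\,\Big(n+\sum_{e\in E}(\beta^{-2}+J_e^2)\Big).
\end{align*}
It remains to recall that $|E|\le3n$.
\end{proof}

\begin{corollary}[$\alpha\le0$]\label{CorAlpha}
Let $G_l=(V_l,E_l)$ be simple planar graphs with couplings $J_e\ge0$ such that $|V_l|^{-1}\sum_{e\in E_l}J_e^2$ is bounded. Suppose that $|V_l|^{-1}\log Z_{G_l}(\beta)\to f(\beta)$ for all $\beta>0$. Then $f\in C^1(0,\infty)$, and for each $\beta_c>0$,
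\[
|f'(\beta)-f'(\beta_c)|=O\Big(|\beta-\beta_c|\log\frac1{|\beta-\beta_c|}\Big)\qquad\text{as }\beta\to\beta_c .
\]
In particular, a singularity $|f'(\beta)-f'(\beta_c)|=|\beta-\beta_c|^{1-\alpha+o(1)}$ on either side of $\beta_c$ must have $\alpha\le0$.
\end{corollary}

\begin{proof}
Edges with $J_e=0$ can be deleted. By Theorem~\ref{ThmB}, the derivatives of the finite-volume free energies are locally equicontinuous, with the stated modulus. They are locally bounded by convexity. So they converge locally uniformly to $f'$.
\end{proof}

By the ergodic theorem, the corollary applies almost surely to boxes of $\Z^2$ with stationary ergodic couplings of finite variance.

\begin{remark}[sharpness]
For the homogeneous square lattice, $|f'(\beta)-f'(\beta_c)|$ is of order $|\beta-\beta_c|\log|\beta-\beta_c|^{-1}$ by \cite{Ons}. So Theorem~\ref{ThmB} is optimal. By its proof, the factor $\log(2m)$ in Theorem~\ref{ThmA} cannot be replaced by $o(\log m)$ either.
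\end{remark}

\appendix
\section{Two lemmas on symmetric matrices}

All matrices below are real, symmetric and of size $2\times2$.

\begin{lemma}\label{LemA1}
Let $\mathcal Q$ be a finite set of matrices with $|\det(Q-Q')|\le L^2$ for all $Q,Q'\in\mathcal Q$. Then there is $C\in\mathrm{SL}_2(\R)$ such that $\tr(C^\top QC)$ varies by at most $5L$ on $\mathcal Q$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the set of differences of elements of $\mathcal Q$. We may assume that $\mathcal D\ne\{0\}$. The identity
\[
2(Q_1-Q_2\,|\,Q_3-Q_4)=\det(Q_1-Q_4)+\det(Q_2-Q_3)-\det(Q_1-Q_3)-\det(Q_2-Q_4)
\]
shows that $|2(D\,|\,D')|\le4L^2$ for $D,D'\in\mathcal D$.

Choose $p_1$ with $m:=\max_{D\in\mathcal D}|D[p_1]|>0$, and let the maximum be attained at $D_0$. Choose $p_2$ with $p_1\wedge p_2=1$ and $\langle D_0p_1,p_2\rangle=0$. Then $|D_0[p_2]|\le L^2/m$, and
\[
2(D_0\,|\,D)=D_0[p_1]\,D[p_2]+D_0[p_2]\,D[p_1].
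\]
Hence $|D[p_2]|\le5L^2/m$ for all $D\in\mathcal D$. Replace $p_1,p_2$ by $tp_1,t^{-1}p_2$ so that both bounds become $\sqrt5L$, and take these two vectors as the columns of $C$.
\end{proof}

\begin{lemma}\label{LemA2}
Let $Q_0<Q_1<\dots<Q_n$ satisfy $-\frac14\le\det Q_l\le0$ and $\det(Q_{l+1}-Q_l)\ge100^2$. Then $\sqrt{\det(Q_n-Q_0)}\ge50^n$ for $n\ge1$.
\end{lemma}

\begin{proof}
For $i<j$, put $\lambda_{ij}:=\sqrt{\det(Q_j-Q_i)}$ and $g_{ij}:=-(Q_i\,|\,Q_j)$. Put also $\varepsilon_i:=-\det Q_i\in[0,\frac14]$. Then $g_{ij}=\frac12(\lambda_{ij}^2+\varepsilon_i+\varepsilon_j)$, so $\frac12\lambda_{ij}^2\le g_{ij}\le\lambda_{ij}^2$. For $i<j<k$, the inequality $\lambda_{ik}\ge\lambda_{ij}+\lambda_{jk}$ shows that $g_{ij},g_{jk}\le g_{ik}$.

The form $(\cdot\,|\,\cdot)$ has signature $(1,2)$, so the Gram determinant of $Q_i,Q_j,Q_k$ is nonnegative. This means that
\[
\varepsilon_i\varepsilon_j\varepsilon_k+2g_{ij}g_{jk}g_{ik}\le\varepsilon_ig_{jk}^2+\varepsilon_jg_{ik}^2+\varepsilon_kg_{ij}^2\le\tfrac34g_{ik}^2 .
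\]
Hence $\lambda_{ik}^2\ge\frac23\lambda_{ij}^2\lambda_{jk}^2$. In particular, $\lambda_{0,l+1}\ge50\lambda_{0l}$ for $l\ge1$, and the claim follows by induction.
\end{proof}

\end{document}
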